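\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage[hypertexnames=false]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\jp}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}
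\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title{Construction and Localization of the Three-Dimensional Wess--Zumino Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W$ be a cubic polynomial on $\C^n$ whose leading part has an isolated critical point. We construct the path integral of the $\mathcal N=2$ Wess--Zumino model with superpotential $W$ on a flat three-torus, at arbitrary coupling and without counterterms. We prove that it localizes: the integral of any observable annihilated by a supercharge equals a finite dimensional Berezin integral over the constant fields. In particular the partition function is $2^n$.

Along the way, we bound the fermionic Pfaffian in a free field background and show that supersymmetry turns bounds which are uniform in the cutoff into convergence.
\end{abstract}

\maketitle
\tableofcontents

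\section{Introduction}

An integral with an odd symmetry can often be evaluated exactly from data on a small subspace. The classical examples are the formulas of Duistermaat and Heckman \cite{DH}, Berline and Vergne \cite{BV}, and Atiyah and Bott \cite{AB}. Schwarz and Zaboronsky \cite{SZ} formulated the mechanism as a theorem about an odd vector field on a finite dimensional supermanifold. Zakharevich \cite{Z} computed the integral when the vanishing locus is non-degenerate of any dimension, and Serganova and Vaintrob \cite{SV} treated cs manifolds.

These theorems are models for an argument about path integrals, which has been a main source of exact results in quantum field theory \cite{W,P}. There the integral to be localized is in general not known to exist. For interacting theories with spacetime supersymmetry, the published constructions that we know of are in dimension at most two. The closest to our subject is that of Jaffe, Lesniewski and Weitsman \cite{JLW1,JLW2}, who constructed the two-dimensional $\mathcal N=2$ Wess--Zumino model and computed its index. Localization for the scalar supersymmetry of Parisi and Sourlas is also rigorous \cite{KLP,ADG}.

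In three dimensions, the constructive work on the $\phi^4$ model \cite{GJ,BG} and on the Yukawa model \cite{MS} uses counterterms and does not involve supersymmetry. Kadoh and Suzuki \cite{KS} proposed to define the three-dimensional Wess--Zumino model by truncating Fourier modes, a regularization which goes back to Bartels and Bronzan \cite{BB}. They justified the proposal to all orders of perturbation theory and left its non-perturbative validity open.

In this paper we prove that the truncated integrals converge, and that the limit obeys the localization formula (Theorem \ref{thm:main}). The limit $I$ is defined on all polynomials in the smeared bosonic and fermionic fields. It is invariant under the four supercharges and is not Gaussian. If an observable is annihilated by one supercharge, its integral reduces to the constant fields. For a holomorphic polynomial $\cO$ in the scalar field this gives
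\[
I(\cO)=\sum_{W'(z)=0}\mult(z)\,\cO(z),\qquad\text{and in particular}\qquad I(1)=2^n .
\]
To our knowledge this is the first construction of an interacting path integral with spacetime supersymmetry in three dimensions. We work on a torus with periodic fermions, and we do not address the infinite volume limit or reflection positivity. Our cutoffs include smooth ones and the sharp cubical one of \cite{BB} and \cite[(2.11)]{KS}, but not the sharp spherical one.

We summarize the argument. A cutoff $r$ at momentum $N$ defines an integral $I_r$ over a finite dimensional supermanifold. The action depends on $r$ only through the term
\[
Q_1Q_2\bar Q_1\bar Q_2\sum_p r(p)^{-1}|\hat\phi(p)|^2,
\]
where $Q_\alpha,\bar Q_\alpha$ are the supercharges. One integration by parts, as in \cite{SZ,Z}, shows that $I_r(\cO)$ is independent of $r$ when $\cO$ is supersymmetric. For an arbitrary $\cO$ we integrate by parts four times. The variation of $I_r(\cO)$ then becomes a correlation with $\sum_{|p|\sim N}|\hat\phi(p)|^2$, and this quantity fluctuates only by about $N^{-1/2}$. The gain is a non-perturbative form of the improved power counting of supergraphs \cite{GSR}.

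To use it, we need bounds on the absolute value of the integrand which are uniform in $N$ (Theorem \ref{thm:stability}). We follow the variational method of Barashkov and Gubinelli \cite{BG}, including their way of completing the square. Three further difficulties arise. The first is that the Yukawa term is not uniformly form bounded by the Dirac operator. We handle it by combining Schatten norm estimates in the style of Seiler \cite{Se} with a version of the paracontrolled ansatz \cite{GIP,AC}. The second is that with a supersymmetric cutoff the quartic term does not control the $L^4$ norm. The third is that no counterterms are available, so the divergences of the mass and of the vacuum energy must be shown to cancel.

In \S\ref{sec:prelim} we collect estimates for determinants and for polynomials in a Gaussian field. In \S\ref{sec:model} we define the model with a cutoff and derive the cancellations. In \S\ref{sec:stability} we prove the uniform bounds. In \S\ref{sec:loc} we remove the cutoff and prove the localization theorem.

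\section{Determinants and Gaussian Polynomials}\label{sec:prelim}

\subsection{Conventions}

Let $\T$ be a flat three-torus. We take its volume to be one, since a change of scale can be absorbed in the superpotential. Let $\Gamma$ be the lattice of momenta. We write $f=\sum_p\hat f(p)e^{ip\cdot x}$ and $\jp p=(1+|p|^2)^{1/2}$, and identify functions on $\Gamma$ with Fourier multipliers. The norm of $L^a(\T)$ is $\norm\cdot_a$ and the Schatten norms are $\norm\cdot_{\Sch_a}$. Gradients and Hessians of functionals refer to the real inner product $(f,g)=\re\int\bar f\cdot g$.

Fix a basis of $\Gamma$ and let $|p|_\infty$ be the maximum norm in this basis. For $j\ge0$ let $P_{\le j}$ be the projection to $|p|_\infty<2^j$, and put $P_{\le j}=0$ for $j<0$. Set $P_{<j}=P_{\le j-1}$, $P_j=P_{\le j}-P_{<j}$ and $P_{>j}=1-P_{\le j}$. Thus $P_0$ projects to the constants. We call the momenta selected by $P_j$ the $j$th shell. By the theorem of M.~Riesz these projections are uniformly bounded on $L^a$ for $1<a<\infty$. We use the elementary bounds
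\begin{equation}\label{eq:sums}
\begin{gathered}
\sum_k\jp k^{-2}\jp{k-p}^{-2}\lesssim\jp p^{-1},\qquad
\sum_{|k|\le M}\jp k^{-1}\jp{k-p}^{-2}\lesssim\log(2+M),\\
\sum_k\jp k^{-3}\jp{k-p}^{-2}\lesssim\jp p^{-2}\log(2+|p|).
\end{gathered}
\end{equation}

Implicit constants never depend on the cutoff scale. For random variables depending on a scale $M\ge1$, the notation $R\prec M^\alpha$ means that $(\E|R|^m)^{1/m}\le C_{m,\varepsilon}M^{\alpha+\varepsilon}$ for all $m$ and all $\varepsilon>0$. The letter $\Xi$ denotes a random variable $\Xi\ge1$, changing from line to line, each of whose moments is bounded uniformly in the cutoff. If $R_j\prec M^\alpha$ with $M=2^j$, then summing over $j$ shows that $|R_j|\le\Xi M^{\alpha+\varepsilon}$ for all $j$ at once. Throughout the paper
\[
\tau=16/5 .
\]

\subsection{A Determinant Inequality}

In a word $\omega$ in two letters $K_1,K_2$, give $K_i$ the weight $i$. Let $|\omega|$ be the length of the word.

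\begin{lem}\label{lem:det}
Let $K_1,K_2,K_3$ be operators on a finite dimensional Hilbert space and put $\Lambda=\norm{K_1}_{\Sch_{2\tau}}^{2\tau}+\norm{K_2}_{\Sch_\tau}^\tau$. Then, with an absolute constant $C$,
\[
\log|\det(1+K_1+K_2+K_3)|\le\re\sum_{\omega}\frac{(-1)^{|\omega|+1}}{|\omega|}\tr\omega+C\big(\Lambda+\norm{K_3}_{\Sch_1}\big),
\]
where the sum is over the nonempty words in $K_1,K_2$ of weight at most $6$.
\end{lem}

\begin{proof}
For $i=1,2$ write $K_i=K_i'+K_i''$, where $K_i''$ is the part of the singular value decomposition with singular values above $1/4$. The rank and the trace norm of $K_i''$ are $O(\Lambda)$. Since $\norm{(1+K_1'+K_2')^{-1}}\le2$, the left side is at most
\[
\log|\det(1+K_1'+K_2')|+2\norm{K_1''+K_2''+K_3}_{\Sch_1}.
\]
Expand the logarithm in words in $K_1',K_2'$. A word of weight above $6$ begins with a subword of weight $7$ or $8$ having at most seven letters. As $2\tau<7$, H\"older's inequality bounds the trace norm of this subword by $\Lambda$. The words of length $\ell$ and weight above $6$ therefore contribute at most $2^\ell4^{7-\ell}\Lambda$, which is summable.

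In a word of weight $e\le6$, replacing each $K_i'$ by $K_i$ adds boundedly many operators of rank $O(\Lambda)$ whose $\Sch_{2\tau/e}$ norm is at most $\Lambda^{e/2\tau}$. Each of them has trace norm $O(\Lambda)$.
\end{proof}

\subsection{Polynomials in a Free Field}

We use Wick's theorem and the equivalence of all moments of a Gaussian polynomial of bounded degree \cite{J}. Consider finitely many real centered fields $X^i$ on $\T$ which are jointly Gaussian and jointly stationary, with $\E|\hat X^i(p)|^2\lesssim\jp p^{-2}$. Complex fields are treated through their real and imaginary parts. A random variable has \emph{type $(d,p)$ at scale $M$} if it is a sum of boundedly many expressions
\[
\sum_{p_1+\dots+p_d=p}a(p_1,\dots,p_d)\,\hat X^{i_1}(p_1)\cdots\hat X^{i_d}(p_d),
\]
where $|a|\lesssim1$ and the sum is restricted to $|p_1|,\dots,|p_d|\lesssim M$.

\begin{lem}\label{lem:chaos}
Let $R$ have type $(d,p)$ at scale $M$.
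\begin{enumerate}[\rm(a)]
\item If $d$ is even, then $\Var R\lesssim M^{d-2}$.
\item If $d$ is odd, then $R$ minus its component in the first Wiener chaos is $\prec M^{(d-3)/2}$.
\end{enumerate}
Let $\mathsf R$ be an operator whose matrix entries $\mathsf R_{kl}$ in the Fourier basis have type $(d,k-l)$ and vanish unless $|k|,|l|\lesssim M$.
\begin{enumerate}[\rm(a)]
\setcounter{enumi}{2}
\item We have $\norm{\mathsf R}_{L^2\to L^2}\prec M^{d/2}$.
\item If $d$ is even and $0<s\le1$, then $\norm{\mathsf R-\E\mathsf R}_{H^s\to H^{-s}}\prec M^{d/2-s/4}$.
\end{enumerate}
\end{lem}

\begin{proof}
Each contraction costs a factor $O(M)$. Hence the component of $R$ in the chaos of order $e$ has second moment
\[
\lesssim M^{d-e}\sum_{p_1+\dots+p_e=p,\ |p_i|\lesssim M}\ \prod_i\jp{p_i}^{-2}.
\]
By \eqref{eq:sums} the sum is $O(1)$ for $e=2$ and $O(M^{e-3}\log(2+M))$ for $e\ge3$. This gives (a) and (b).

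In $\E\tr(\mathsf R^*\mathsf R)^m$, all matrix indices are determined by the first one and by the $2md$ momenta of the fields. These momenta are paired by Wick's theorem. The expectation is thus $O_m(M^{3+md})$, which gives (c).

By (a), the block $|k|,|l|\le M^{1/4}$ of $\mathsf R-\E\mathsf R$ has Hilbert--Schmidt norm $\prec M^{d/2-1/4}$. On the other three blocks the Sobolev weights gain $M^{-s/4}$ over (c). This gives (d).
\end{proof}

\begin{defn}
An even, real, translation invariant polynomial functional $V$ of degree at most six is \emph{marginal at scale $M$} if, for $d=2,4,6$ and each $\varepsilon>0$, its part of degree $d$ has Fourier kernel $O_\varepsilon(M^{1-d/2+\varepsilon})$.
\end{defn}

\begin{lem}\label{lem:marginal}
Let $V$ be marginal at scale $M=2^j$ and suppose $X=P_{\le j}X$. Then $\mu=\E\nabla^2V(X)$ is a Fourier multiplier with symbol $O(M^\varepsilon)$, and
\begin{align*}
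\norm{P_{\le j}(\nabla V(X)-\mu X)}_{H^{-3/4}}&\prec M^{-1/4},\\
\norm{P_{\le j}(\nabla^2V(X)-\mu)P_{\le j}}_{H^{1/4}\to H^{-1/4}}&\prec M^{-1/16}.
\end{align*}
\end{lem}

\begin{proof}
The bound on $\mu$ follows by counting contractions. By Gaussian integration by parts, $\mu X$ is the first chaos component of $\nabla V(X)$. By Lemma \ref{lem:chaos}(b), each Fourier coefficient of the difference is $\prec M^{-1}$, which gives the first estimate. The second is Lemma \ref{lem:chaos}(d).
\end{proof}

\section{The Wess--Zumino Model with a Cutoff}\label{sec:model}

\subsection{Fields and Supercharges}

Let $W$ be a polynomial of degree three on $\C^n$, with gradient $W'$, Hessian $W''$ and cubic part $W_3$. We always assume that $W_3'(z)\ne0$ for $z\ne0$. For $n=1$ this is automatic. It implies
\begin{equation}\label{eq:elliptic}
|z|^2\lesssim1+|W'(z)|.
\end{equation}

\begin{defn}
A \emph{weight} is an even, finitely supported function $r:\Gamma\to[0,1]$ with $r(0)=1$. It is an \emph{$(N,A)$-cutoff} if $r(p)=1$ for $|p|_\infty\le N$, $r(p)=0$ for $|p|_\infty>AN$, and the multiplier $r$ has norm at most $A$ on $L^6$.
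\end{defn}

The $(N,A)$-cutoffs form a convex set. By duality and interpolation they are bounded by $A$ on $L^a$ for $6/5\le a\le6$. Examples, with $A$ independent of $N$, are the indicator function of $|p|_\infty\le N$ and the dilates of a smooth bump function. Our constants may depend on $\T$, $W$ and $A$.

The fields are two even fields $\phi,F$ and four odd fields $\psi_1,\psi_2,\bar\psi_1,\bar\psi_2$, each with $n$ components. For a weight $r$, let $\cM_r$ be the linear supermanifold, with complex valued functions, whose coordinates are the Fourier coefficients of these fields with momenta in $\supp r$. The even coordinates are complex and the odd ones are independent. We write $\psi(p)$ for the coefficient of $e^{ip\cdot x}$ in $\psi$, and $\bar\psi(p)$ for that of $e^{-ip\cdot x}$ in $\bar\psi$.

\begin{defn}
An \emph{observable} is a polynomial of finite degree in the Fourier coefficients of $\phi,\bar\phi,F,\bar F,\psi,\bar\psi$ whose coefficients decay faster than every power of the momenta. It restricts to a polynomial on each $\cM_r$.
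\end{defn}

Let $\sigma(p)=\sum_\mu p_\mu\sigma_\mu$, where $\sigma_\mu$ are the Pauli matrices. Let $D=(D_{\alpha\beta})$ be the Dirac operator with symbol $\sigma(p)$, and let $\epsilon$ be the antisymmetric matrix with $\epsilon_{12}=1$. Define odd vector fields by
\begin{align*}
Q_\alpha\phi&=\psi_\alpha,&Q_\alpha\psi_\beta&=\epsilon_{\alpha\beta}F,&Q_\alpha F&=0,\\
\bar Q_\beta\phi&=0,&\bar Q_\beta\psi_\alpha&=D_{\alpha\beta}\phi,&\bar Q_\beta F&=D_{1\beta}\psi_2-D_{2\beta}\psi_1,\\
\bar Q_\alpha\bar\phi&=\bar\psi_\alpha,&\bar Q_\alpha\bar\psi_\beta&=\epsilon_{\alpha\beta}\bar F,&\bar Q_\alpha\bar F&=0,\\
Q_\alpha\bar\phi&=0,&Q_\alpha\bar\psi_\beta&=D_{\alpha\beta}\bar\phi,&Q_\alpha\bar F&=D_{\alpha1}\bar\psi_2-D_{\alpha2}\bar\psi_1.
\end{align*}
They do not mix momenta. Their only nonzero brackets are $[Q_\alpha,\bar Q_\beta]=D_{\alpha\beta}$, so they anticommute on translation invariant functions. A \emph{supercharge} is a nonzero complex linear combination of these four vector fields. Using $D_{22}=-D_{11}$ and $\det\sigma(p)=-|p|^2$, we find
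\begin{equation}\label{eq:Dterm}
\cK_p:=Q_1Q_2\bar Q_1\bar Q_2|\hat\phi(p)|^2=|p|^2|\hat\phi(p)|^2+|\hat F(p)|^2+\bar\psi(p)\sigma(p)\psi(p).
\end{equation}
The action is $\cS_r=\sum_{p\in\supp r}r(p)^{-1}\cK_p+\cS_W$, where
\begin{align*}
\cS_W&=iQ_1Q_2\int_\T W(\phi)+i\bar Q_1\bar Q_2\int_\T\overline{W(\phi)}\\
&=i\int_\T\Big(F\cdot W'(\phi)+\bar F\cdot\overline{W'(\phi)}+\psi_1W''(\phi)\psi_2+\bar\psi_1\overline{W''(\phi)}\bar\psi_2\Big).
\end{align*}
By the bracket relations, every supercharge annihilates $\cS_r$.

\subsection{Integration}

For each momentum and each of the $n$ components we use the measure $\pi^{-2}d^2\hat\phi\,d^2\hat F$. We normalize the Berezin integral of $\psi_1\psi_2\bar\psi_1\bar\psi_2$ to be $1$ if $p\ne0$ and $-1$ if $p=0$. For $p\ne0$ the integral of $e^{-\cK_p/r(p)}$ is then $1$. Define
\[
I_r(\cO)=\int_{\cM_r}\cO\,e^{-\cS_r},
\]
where $\phi$ is integrated last. If $r$ is the indicator function of $\{0\}$, then $\cM_r$ is the space of constant fields, of dimension $4n|4n$. We denote the corresponding integral by $I_{\rm const}$.

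\begin{lem}\label{lem:ibp}
The integral $I_r(\cO)$ converges, and integration by parts is valid in it. In particular $I_r(Q\cO)=0$ for every supercharge $Q$. On weights supported in a fixed finite set, $I_r(\cO)$ is continuous in $r$. It may be differentiated under the integral sign as long as the support does not change.
\end{lem}

\begin{proof}
Rescale all coordinates of momentum $p$ by $r(p)^{1/2}$. This has Berezinian one, and the resulting formula is also valid when some $r(p)$ vanish. Write $\phi=z+\phi'$ with $z$ constant and $\phi'$ of mean zero. Integrating over $F$ and the odd variables leaves a polynomial, times a fixed Gaussian in the rescaled $\phi'$, times $\exp(-\sum_pr(p)|\widehat{W'(\phi)}(p)|^2)$. By \eqref{eq:elliptic} and $x^2\ge2\varepsilon x-\varepsilon^2$,
\[
|\widehat{W'(\phi)}(0)|^2\ge\varepsilon\big(C^{-1}|z|^2-C\norm{\phi'}_2^2-C\big)\qquad(0<\varepsilon<1).
\]
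For small $\varepsilon$ this gives Gaussian decay in all of $\phi$, uniformly in $r$. The claims follow, since the supercharges are linear and have zero divergence.
\end{proof}

The next proposition is the deformation argument of \cite{SZ,Z}. The density is not compactly supported, so we give the proof.

\begin{prop}\label{prop:finite}
If $Q\cO=0$ for some supercharge $Q$, then $I_r(\cO)=I_{\rm const}(\cO)$ for every weight $r$.
\end{prop}

\begin{proof}
Complete $Q$ to a basis of the supercharges. Since $|\hat\phi(p)|^2$ is translation invariant, \eqref{eq:Dterm} shows that $\cK_p$ is in the image of $Q$. Multiply $r(p)$ by $\lambda\in(0,1]$ for all $p\neq0$. The derivative of the integral in $\lambda$ is a combination of integrals of $\cO\cK_p$, and these vanish by Lemma \ref{lem:ibp}. Now let $\lambda\to0$.
\end{proof}

\subsection{The Effective Action}\label{sub:effective}

To treat the lower order terms of $W$ together with $W_3$, we append to $\phi$ a component $\phi^0\equiv1$. Then $W'(\phi)=q(\phi)$ and $W''(\phi)=w(\phi)$, where $q$ is homogeneous quadratic and $w$ is linear on $\C^{n+1}$. We write $q(\cdot,\cdot)$ for the symmetric bilinear map with $q(\phi,\phi)=q(\phi)$. The functionals below are defined on all $\C^{n+1}$-valued trigonometric polynomials.

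Put $c(p)=r(p)|p|^{-2}$ and $c(0)=0$. Let $X$ be the field with $X^0=0$ whose other coefficients $\hat X^a(p)$ are independent circular complex Gaussians of variance $c(p)$. Let $\gamma$ be its law. We identify $z\in\C^n$ with the constant field $(1,z)$. Define
\[
U(\phi)=\sum_{p\ne0}r(p)|\widehat{q(\phi)}(p)|^2,\quad U_0(\phi)=|\widehat{q(\phi)}(0)|^2,\quad
m(\phi)=\begin{pmatrix}0&\overline{w(\phi)}\\w(\phi)&0\end{pmatrix},\quad S=cD .
\]
Here $S$ acts on the spinor index, and $m$ acts on the remaining indices.

The transpose of $D$ is $\epsilon D\epsilon^{-1}$. After the substitution $\bar\psi=\epsilon\psi'$, the fermionic part of the action is therefore
\[
-\frac12\int_\T(\psi',\psi)\,\epsilon\,\big(r^{-1}D-im(\phi)\big)\binom{\psi}{\psi'}.
\]
For a monomial $\chi$ in the odd coordinates, let $\cP_\chi(\phi)$ be the integral over the odd variables with $\chi$ inserted, divided by $\prod_{p\ne0}(|p|/r(p))^{2n}$. It vanishes if $\deg\chi$ is odd. If $\chi=\chi_1\cdots\chi_{2d}$, add $\sum\eta_i\chi_{2i-1}\chi_{2i}$ to the action and apply Cauchy's estimate on $|\eta_i|=1$. Since the square of a Pfaffian is a determinant,
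\begin{equation}\label{eq:pf}
|\cP_\chi(\phi)|^2\le\sup_\eta\big|\det\big(1-P_0-i(S+P_0)(m(\phi)+E_\eta)\big)\big| .
\end{equation}
The matrix $E_\eta$ has at most $2d$ nonzero entries in the Fourier basis, each of modulus one. The determinant is taken on $\C^{4n}$-valued functions with momenta in $\supp r$.

If $\omega$ is a monomial in coordinates of $F,\bar F$ with momenta $p_i$, and $h$ is a polynomial in $\phi,\bar\phi$, then
\begin{equation}\label{eq:reduced}
I_r(\chi\omega h)=\pi^{-n}\int\big(h\,\tilde\omega\,\cP_\chi\,e^{-U-U_0}\big)(z+X)\,dz\,d\gamma(X).
\end{equation}
Here $\tilde\omega$ is a polynomial of degree at most $\deg\omega$, with bounded coefficients, in the $\widehat{q(\phi)}(\pm p_i)$ and their conjugates. We write
\[
d\nu_\chi=|\cP_\chi|\,e^{-U-U_0}\,dz\,d\gamma
\]
for the corresponding positive measure on the fields $\phi=z+X$. The first terms in the expansion of the effective action are the real functionals
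\[
V_1=U-\tfrac14\tr(Sm)^2,\qquad V_2=\tfrac18\tr(Sm)^4,\qquad V_3=-\tfrac1{12}\tr(Sm)^6 .
\]
Traces with an odd number of factors $m$ vanish, because $m$ is off-diagonal.

\subsection{Cancellations}

We begin with the vacuum energy.

\begin{lem}\label{lem:vacuum}
With all $V_i$ evaluated at $X$,
\[
\E V_1=0,\qquad\E V_2=\tfrac12\Var V_1,\qquad\E V_3-\Cov(V_1,V_2)+\tfrac16\E V_1^3=0 .
\]
\end{lem}

\begin{proof}
Delete all coordinates of momentum zero and use the superpotential $gW_3$ with $g$ real. The proof of Proposition \ref{prop:finite} shows that the integral of $1$ in this model equals $1$. Thus
\[
\E\big[e^{-g^2U(X)}\det(1-igSm(X))^{1/2}\big]=1,
\]
where the square root is a polynomial in $g$ with constant term $1$. The left side is smooth in $g$. The Taylor series of the integrand is that of $\exp(-g^2V_1-g^4V_2-g^6V_3-\cdots)$. Take logarithms and compare the coefficients of $g^2$, $g^4$ and $g^6$.
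\end{proof}

For the mass, put $\beta(p)=\frac12\sum_kc(k)c(p-k)\lesssim\jp p^{-1}$. The substitution $k\mapsto p-k$ gives
\begin{equation}\label{eq:parity}
\sum_kc(k)c(p-k)\,k=\beta(p)\,p .
\end{equation}

\begin{lem}\label{lem:mass}
The part of $\E V_1(X+\varphi)$ which is quadratic in $\varphi$ is
\[
\Sigma(\varphi)=\sum_p|p|^2\beta(p)\,|\widehat{w(\varphi)}(p)|^2,
\]
where matrices carry the Hilbert--Schmidt norm. The quadratic part of
\[
\E V_2(X+\varphi)-\tfrac12\Var V_1(X+\varphi)
\]
has symbol $O(\log(2+|p|))$.
\end{lem}

\begin{proof}
Put $h=w(\varphi)$, so that $q(X+\varphi)=q(X)+hX+q(\varphi)$. We use $r(k)=|k|^2c(k)$ for $k\ne0$, and $\tr\sigma(k)\sigma(l)=2k\cdot l$. The field $X$ contracts only with $\bar X$. By \eqref{eq:parity}, the coefficient of $|\hat h(p)|^2$ in $\E V_1(X+\varphi)$ is
\[
\sum_k\big(|k|^2-k\cdot(k-p)\big)c(k)c(k-p)=|p|^2\beta(p).
\]

It follows that, up to a constant, $V_1$ is the Wick ordering of $U+\Sigma$. Let $w_{abc}$ be the third derivatives of $W$ and set
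\[
\vartheta(p)=\sum_{a,d,e}\Big|\sum_b\hat h_{ab}(p)\bar w_{bde}\Big|^2,\qquad
[f]=\sum_{p,k}\vartheta(p)\,|k|^2c(k)^2\beta(k)\,c(k-p)\,f(k,p).
\]
In $V_2=\frac14\tr(S\bar wSw)^2$ there are four ways to contract a $w$ with a $\bar w$. In each, the two are adjacent, and by \eqref{eq:parity} the contraction inserts $\beta(k)\sigma(k)$ into the loop. So the quadratic part of $\E V_2(X+\varphi)$ is $[\,2k\cdot(k-p)\,]$.

The quadratic part of $\frac12\Var V_1(X+\varphi)$ has one term from each of the first three chaoses. The third chaos gives
\[
\E\Big|\sum_{k\ne0}r(k):\!\overline{\widehat{q(X)}(k)}\cdot\widehat{hX}(k)\!:\Big|^2=[\,|k|^2\,].
\]
The second gives
\[
\Cov\Big(\Sigma(X),\sum_{k\ne0}r(k)|\widehat{hX}(k)|^2\Big)=[\,|k-p|^2\,].
\]
The first gives $\frac12\E(\nabla\Sigma(X),\varphi)^2$, whose symbol is $O(c(p)|p|^4\beta(p)^2)=O(1)$. Finally,
\[
2k\cdot(k-p)-|k|^2-|k-p|^2=-|p|^2,
\]
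and $[\,|p|^2\,]$ has symbol $O(\log(2+|p|))$ by the last bound in \eqref{eq:sums}.
\end{proof}

\section{Ultraviolet Stability}\label{sec:stability}

In this section $r$ is an $(N,A)$-cutoff. The fields $\phi$, $Z$ and $Y$ have momenta in $\supp r$.

\subsection{The Quartic Term}

Let $\phi^\sharp$ be the projection of $\phi$ to $|p|_\infty>N/4$.

\begin{lem}\label{lem:coercive}
If $\phi^0\equiv1$ and $2\le a\le4$, then
\[
\norm\phi_a\lesssim1+(U(\phi)+U_0(\phi))^{1/4}+\norm{\phi^\sharp}_a .
\]
\end{lem}

\begin{proof}
Put $\phi^\flat=\phi-\phi^\sharp$. Let $v$ be a smooth multiplier with values in $[0,1]$, equal to $1$ for $|p|_\infty\le N/2$ and to $0$ for $|p|_\infty>N$, whose kernel is bounded in $L^1$. Then $q(\phi^\flat)=vq(\phi^\flat)$. By \eqref{eq:elliptic},
\begin{align*}
\norm{\phi^\flat}_a^2&\lesssim1+\norm{vq(\phi)}_2+\norm{q(\phi)-q(\phi^\flat)}_{a/2}\\
&\lesssim1+(U+U_0)^{1/2}+\norm{\phi^\sharp}_a\big(\norm{\phi^\flat}_a+\norm{\phi^\sharp}_a\big).
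\end{align*}
Young's inequality finishes the proof.
\end{proof}

\subsection{The Pfaffian}

For a polynomial $V$, let $V^{\le2}(X;Z)$ be the part of $V(X+Z)$ of degree at most two in $Z$.

\begin{prop}\label{prop:pf}
For every $\phi$ we have $\log|\cP_\chi(\phi)|\le C(1+N\norm\phi_2^2)$. Moreover, simultaneously for all $Z$,
\[
U(X+Z)-\log|\cP_\chi(X+Z)|\ge V_1(X+Z)+V_2^{\le2}(X;Z)+V_3(X)-\Xi\big(1+\norm Z_\tau^\tau\big).
\]
The constant $C$ and the moments of $\Xi$ depend on $\chi$ only through its degree.
\end{prop}

\begin{proof}
Write the operator in \eqref{eq:pf} as $1+K$. Then $\tr K=O(1)$, and on $H^{1/2}$ we have
\[
\norm K_{\Sch_2}^2\lesssim1+\sum_{k,l\in\supp r}\jp k^{-1}\jp l^{-1}|\hat\phi(k-l)|^2\lesssim1+N\norm\phi_2^2 .
\]
The first claim follows from $\log|\det(1+K)|\le\re\tr K+\frac12\norm K_{\Sch_2}^2$.

For the second claim, put $\kappa=1/100$ and split $m(X)=m_>+m_\le$, where
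\[
m_>=\sum_jP_jm(X)P_{<j},\qquad m_\le=\sum_jP_{\le j}m(X)P_j .
\]
With $M=2^j$, Lemma \ref{lem:chaos}(c) gives $\norm{P_{\le j}m(X)P_{\le j}}\prec M^{1/2}$. Hence
\begin{equation}\label{eq:para}
\norm{Sm_>}_{L^2\to H^{1/2-\kappa}}+\norm{m_\le}_{H^{1/2+\kappa}\to L^2}\le\Xi .
\end{equation}
These two bounds cannot be composed, but nevertheless
\begin{equation}\label{eq:resonant}
\norm{m_\le Sm_>}_{H^\kappa\to H^{-\kappa}}\le\Xi .
\end{equation}
Indeed, $m_\le Sm_>=\sum_jP_{\le j}m(X)SP_jm(X)P_{<j}$. By Lemma \ref{lem:chaos}(d), the $j$th term differs from its mean by an operator of norm $\prec M^{-\kappa/4}$. The sum of the means is a multiplier. Its symbol at $k$ is a constant matrix times $\sum_lc(k-l)c(l)\sigma(l)$, summed over $l$ in higher shells than $k$. The sum over all $l$ is $\beta(k)\sigma(k)=O(1)$ by \eqref{eq:parity}. The omitted terms have $|l|\lesssim\jp k$ and contribute $O(\log(2+|k|))$. This proves \eqref{eq:resonant}.

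We now transfer the determinant to a larger space. Let $\mathcal H=H^{1/2+\kappa}\oplus H^\kappa$, with momenta restricted to $\supp r$, and put $\iota(a,b)=a-iSm_>b$. By \eqref{eq:para} and \eqref{eq:resonant},
\[
\norm\iota_{\mathcal H\to H^{1/2-\kappa}}+\norm{m_\le\iota}_{\mathcal H\to H^{-\kappa}}\le\Xi .
\]
Define maps into $\mathcal H$ by
\begin{gather*}
\pi_1v=(-iSm_\le v,\ v),\qquad\pi_2v=(-iSm(Z)v,\ 0),\\
\pi_3v=\big(-P_0v-iP_0m(X+Z)v-i(S+P_0)E_\eta v,\ 0\big).
\end{gather*}
Then $\iota\pi_1=-iSm(X)$, $\iota\pi_2=-iSm(Z)$ and $\iota(\pi_1+\pi_2+\pi_3)=K$. Put $K_i=\pi_i\iota$. By cyclicity, $\det(1+K)=\det(1+K_1+K_2+K_3)$, and each word in $K_1,K_2$ has the same trace as the corresponding word in $-iSm(X)$, $-iSm(Z)$.

The operator $K_1$ maps $\mathcal H$ to $H^{1-\kappa}\oplus H^{1/2-\kappa}$ with norm at most $\Xi$. This is a gain of $\frac12-2\kappa$ derivatives, and $2\tau(\frac12-2\kappa)>3$. Thus $\norm{K_1}_{\Sch_{2\tau}}\le\Xi$.

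For $K_2$ we use the inequality $\norm{f(x)g(p)}_{\Sch_a}\le\norm f_a\norm g_{\ell^a}$ for $a\ge2$, which follows by interpolation between $a=2$ and $a=\infty$ as in \cite[Theorem 4.1]{Si}. Applying it twice, with $a=2\tau$, $f=|Z|^{1/2}$ and $g=\jp p^{\kappa-1/2}$, shows that $Sm(Z):H^{1/2-\kappa}\to H^{1/2+\kappa}$ has $\Sch_\tau$ norm $O(\norm Z_\tau)$. So $\norm{K_2}_{\Sch_\tau}\le\Xi\norm Z_\tau$.

Finally $K_3$ has bounded rank, and $P_0m(X)=P_0m_\le$. Hence $\norm{K_3}_{\Sch_1}\le\Xi(1+\norm Z_2)$.

Apply Lemma \ref{lem:det}. The words of even length and weight at most $6$ are all words of length two, the words of length four containing $K_2$ at most twice, and $K_1^6$. After division by two they give $\frac14\tr(Sm(X+Z))^2-V_2^{\le2}(X;Z)-V_3(X)$, as required.
\end{proof}

\subsection{Decomposition into Scales}\label{sub:scales}

Let $\sC$ be the covariance operator of $X$. For $j\ge1$ and $j-1<t\le j$, put $M=2^j$ and $\sC_t=P_j\sC$. Thus $\sC_t$ and $r^{-1}\sC_t$ have norm $O(M^{-2})$, and they vanish for large $t$. Let $B$ be a standard Brownian motion in the finite dimensional space of fields, and realize $X=X_\infty$ by
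\[
X_t=\int_0^t\sC_s^{1/2}\,dB_s .
\]
Integrals in $t$ without limits are over $(0,\infty)$, and a process without a time index denotes its final value. Define
\begin{gather*}
V_{1,t}(\varphi)=\E V_1(\varphi+X-X_t),\qquad b_t=\nabla V_{1,t},\qquad J_t=\tfrac12(b_t,\sC_tb_t),\\
\xi_t=-\int_0^t\sC_sb_s(X_s)\,ds .
\end{gather*}

\begin{lem}\label{lem:scales}
The cubic and linear parts of the map $P_{\le j}b_t$ have kernels $O(1)$ and $O(M)$ respectively. The polynomials $J_t$ and $V_2\circ P_{\le j}-V_2\circ P_{<j}$ are marginal at scale $M=2^j$. Moreover
\[
\norm{X_t}_\infty\prec M^{1/2},\quad\norm{P_{\le j}\nabla^2V_{1,t}(X_t)P_{\le j}}_{L^2\to L^2}\prec M,\quad\norm{r^{-1/2}\dot\xi_t}_2+\norm{\dot\xi_t}_\infty\prec M^{-1/2}.
\]
In particular $\sup_t(\norm{\xi_t}_\infty+\norm{\xi_t}_{H^{1/4}})\le\Xi$.
\end{lem}

\begin{proof}
Up to a constant, $V_{1,t}=U+\Sigma_t$, where $\Sigma_t$ is $\Sigma$ minus the quadratic part of $\E U(\varphi+X_t)$. By Lemma \ref{lem:mass} the symbol of $\Sigma_t$ is $O(\jp p+M)$. This gives the kernel bounds for $b_t$ and $J_t$.

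The kernel of $V_2$ is bounded by a constant times $\sum_k\prod_{i=1}^4\jp{k+k_i}^{-1}$, where the successive differences of the $k_i$ are the external momenta. If one of these lies in the $j$th shell, then for each $k$ some factor is $O(M^{-1})$. The product is then $\lesssim M^{-1+\varepsilon}\sum_i\jp{k+k_i}^{-3-\varepsilon}$. This proves the claim about $V_2$, including the case $j=0$.

The bound on the Hessian is Lemma \ref{lem:chaos}(c). Since $\nabla U(X_t)=\frac13\nabla^2U(X_t)X_t$ and $\norm{X_t}_2\prec M^{1/2}$, we also get $\norm{P_jb_t(X_t)}_2\prec M^{3/2}$, which gives the $L^2$ bound on $\dot\xi_t$. By stationarity and the equivalence of moments, $X_t$ and $\dot\xi_t$ obey the same bounds in every $L^a$ with $a<\infty$. Bernstein's inequality with $a$ large gives $L^\infty$.
\end{proof}

\begin{lem}\label{lem:zero}
The random variable
\[
\mathcal V=V_1(X)+V_2(X)+V_3(X)+(\nabla V_2(X),\xi)-\int\big(J_t(X_t)+(\nabla J_t(X_t),\xi_t)\big)\,dt
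\]
has mean zero. If $\mu=\E\nabla^2V_2(X)$ and $\mu_t=\E\nabla^2J_t(X_t)$, then $\mu-\int\mu_t\,dt$ has symbol $O(\log(2+|p|))$.
\end{lem}

\begin{proof}
The process $V_{1,t}(X_t+\varphi)$ is a martingale with quadratic variation $2\int_0^tJ_s(X_s+\varphi)\,ds$. Hence
\[
\tfrac12\Var V_1(X+\varphi)=\int\E J_t(X_t+\varphi)\,dt,
\]
and the second claim follows from Lemma \ref{lem:mass}. For any polynomial $V$, the martingale representation of $V(X_t)$ gives
\[
\Cov(V_1(X),V(X_t))=\E\int_0^t(\nabla V(X_t),\sC_sb_s(X_s))\,ds=-\E(\nabla V(X_t),\xi_t).
\]
Since $\E V_1(X)=0$, It\^o's formula gives $\frac16\E V_1(X)^3=\int\Cov(V_1(X),J_t(X_t))\,dt$. Thus $\E\mathcal V=0$ is the sum of the three identities of Lemma \ref{lem:vacuum}.
\end{proof}

\subsection{The Uniform Bound}

Let $\zeta:\supp r\to[-1,1]$ be even and vanish for $|p|_\infty\le N$. Put
\[
\Theta_\zeta(\phi)=(\phi,\zeta r^{-1}\phi)-\E\big(X,\zeta r^{-1}(X+2\xi)\big).
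\]
The constant subtracted here is $O(N)$.

\begin{thm}\label{thm:stability}
Let $\chi$ be a monomial in the odd coordinates, and let $L\ge0$, $s_0>\frac12$ and $0<\theta<\frac12$. Let $G(\phi)$ be one of the functions
\[
\norm\phi_{H^{-s_0}}^2,\qquad\jp p^{-1}|\widehat{q(\phi)}(p)|,\qquad2^{-2j/3}\big|\norm{P_j\phi}_2^2-\E\norm{P_jX}_2^2\big|,\qquad\big(N^\theta|\Theta_\zeta(\phi)|\big)^{1/2}.
\]
There are $C$ and $N_0$, depending only on $\T,W,A,\deg\chi,L,s_0,\theta$, such that for every $(N,A)$-cutoff with $N\ge N_0$,
\[
\int e^{LG}\,d\nu_\chi\le C .
\]
\end{thm}

We use the following theorem of F\"ollmer, as stated in \cite[Theorem 2]{L}. If a probability measure on paths in a Euclidean space is absolutely continuous with respect to Wiener measure, then under it the coordinate process has the form $B_t+\int_0^tu_s\,ds$. Here $B$ is a Brownian motion, $u$ is adapted, and the relative entropy of the measure equals $\frac12\E\int|u_t|^2dt$.

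\begin{proof}
Fix $z$ and put $\Psi=U+U_0-\log|\cP_\chi|-LG-|z|$. It suffices to bound $\int e^{-\Psi(z+X)}d\gamma$ uniformly in $z$, because $e^{-|z|}$ is integrable. All constants and all moments of $\Xi$ below are independent of $z$.

\medskip\noindent\emph{Step 1: large fields.}
Each $G$ is $O(N^2+N\norm{r^{-1/2}\phi}_2^2)$. By the first part of Proposition \ref{prop:pf} and Lemma \ref{lem:coercive} with $a=2$,
\[
-\Psi(z+X)\le CN^2+CN\norm{r^{-1/2}X^\sharp}_2^2 .
\]
The field $r^{-1/2}X^\sharp$ has $O(N^3)$ independent modes of variance $O(N^{-2})$. So for large $N$ the $L^2(\gamma)$ norm of $e^{-\Psi}$ is at most $e^{CN^2}$.

We have $\E\norm{X^\sharp}_\tau\lesssim N^{1/2}$. The embedding $H^{9/16}\subset L^\tau$ gives $\norm{f^\sharp}_\tau\lesssim N^{-7/16}\norm{\nabla f}_2$. By Gaussian concentration,
\[
\gamma\big(\norm{X^\sharp}_\tau>N^{3/5}\big)\le\exp(-N^{6/5+7/8}/C).
\]
Since $\frac65+\frac78>2$, this event contributes $O(1)$ by the Cauchy--Schwarz inequality. It remains to bound
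\[
\mathcal Z=\int_{\mathcal D}e^{-\Psi(z+X)}\,d\gamma
\]
uniformly over compact subsets $\mathcal D$ of $\{\norm{X^\sharp}_\tau\le N^{3/5}\}$. We may assume $\mathcal Z>0$.

\medskip\noindent\emph{Step 2: entropy.}
Let $x$ be the coordinate process on Wiener space and put $\Phi_t=\int_0^t\sC_s^{1/2}dx_s$. Apply F\"ollmer's theorem to the measure with density $\mathcal Z^{-1}1_{\mathcal D}(\Phi)e^{-\Psi(z+\Phi)}$. From now on $\E$ refers to this measure, and $X_t,\xi_t$ are built from its Brownian motion $B$ as in \S\ref{sub:scales}. Then
\[
z+\Phi_t=X_t+Z_t,\qquad Z_t=z+\int_0^t\sC_s^{1/2}u_s\,ds,
\]
and the formula for the entropy reads
\begin{equation}\label{eq:entropy}
-\log\mathcal Z=\E\Big[\Psi(X+Z)+\frac12\int\norm{u_t}_2^2\,dt\Big].
\end{equation}
The density is bounded. Hence $\E\int\norm{u_t}_2^2dt<\infty$ and $\sup_t\norm{Z_t}_2$ has finite moments. This justifies the uses of It\^o's formula below.

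Let $T$ be the symmetric real four-linear form with $T(\phi,\phi,\phi,\phi)=U(\phi)$. Expand
\[
b_t(X_t+Z_t)=b_t^0+b_t^1+b_t^2+\nabla U(Z_t),
\]
where $b_t^i$ has degree $i$ in $Z_t$. In particular $(b_t^2,f)=12\,T(X_t,Z_t,Z_t,f)$. Since $U(z)=\Sigma(z)=0$, It\^o's formula for $V_{1,t}(X_t+Z_t)$ gives
\[
\E V_1(X+Z)=\E\Big[V_1(X)+U(Z)+\int(b_t^0+b_t^1+b_t^2,\dot Z_t)\,dt\Big].
\]
Define
\[
\ell_t=u_t+\sC_t^{1/2}(b_t^0+b_t^1),\qquad Y_t=Z_t-\xi_t,\qquad R=\int(b_t^2,\dot Y_t)\,dt .
\]
We have $J_t^{\le2}(X_t;Z_t)=\frac12\norm{\sC_t^{1/2}(b_t^0+b_t^1)}_2^2-(b_t^2,\dot\xi_t)$. Completing the square in \eqref{eq:entropy} and applying Proposition \ref{prop:pf}, we obtain
\begin{multline}\label{eq:master}
-\log\mathcal Z\ge\E\Big[\frac12\int\norm{\ell_t}_2^2\,dt+U(Z)+U_0(X+Z)+\mathcal V+R+R'\\
-LG(X+Z)-|z|-\Xi\big(1+\norm Z_\tau^\tau\big)\Big].
\end{multline}
Here $\mathcal V$ is as in Lemma \ref{lem:zero}, and
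\[
R'=(\nabla V_2(X),Y)+\tfrac12(Z,\nabla^2V_2(X)Z)-\int\Big((\nabla J_t(X_t),Y_t)+\tfrac12(Z_t,\nabla^2J_t(X_t)Z_t)\Big)dt .
\]
Put
\[
\cE=1+\int\norm{\ell_t}_2^2\,dt+U(Z)+U_0(Z).
\]
Call a quantity \emph{negligible} if its absolute value is at most $\Xi\cE^{1-\delta}$ for a fixed $\delta>0$. We will show that $R$, $R'$, $U_0(X+Z)-U_0(Z)$ and the second line of \eqref{eq:master} are negligible. As $\E\mathcal V=0$, Young's inequality then gives
\[
-\log\mathcal Z\ge\E\big[\tfrac12(\cE-1)-\Xi\cE^{1-\delta}\big]\ge-C,
\]
which proves the theorem.

\medskip\noindent\emph{Step 3: the size of the drift.}
For $j-1<t\le j$, the bridge $P_j\Phi_t-(t-j+1)P_j\Phi$ is independent of $\Phi$ under Wiener measure. It therefore keeps its Gaussian law under the new measure. Subtracting the corresponding bridge of $X$ and using Doob's inequality, we find
\begin{equation}\label{eq:bridge}
d_j:=\sup_{j-1<t\le j}\norm{Z_t}_2\le\norm Z_2+\Xi M^{2/3}.
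\end{equation}
Since $\dot Y_t=\sC_t^{1/2}\ell_t-\sC_tb_t^1$, Lemma \ref{lem:scales} gives
\begin{equation}\label{eq:y}
y_j:=\Big(\int_{j-1}^j\norm{r^{-1/2}\dot Y_t}_2^2\,dt\Big)^{1/2}\le CM^{-1}\cE^{1/2}+\Xi M^{-1+\varepsilon}d_j .
\end{equation}
Also $Z_t=P_{<j}Z+P_j\xi_t+P_jY_t$, so $d_j\le\norm Z_2+\Xi+y_j$. Inserting \eqref{eq:bridge} into \eqref{eq:y} yields
\[
d_j\le\Xi(1+\norm Z_2)+CM^{-1}\cE^{1/2}.
\]
Use this when $M>\cE^{1/4}$ and \eqref{eq:bridge} otherwise. We get $d_j\le\Xi(\norm Z_2+\cE^{1/4})$ for all $j$. By \eqref{eq:y} and $P_0Y_t=z$, for each $s<1$,
\[
\sup_t\norm{r^{-1/2}Y_t}_{H^s}\le\Xi\big(\cE^{1/2}+\norm Z_2\big).
\]

Since $\Phi\in\mathcal D$, we have $\norm{Y^\sharp}_\tau\le\Xi N^{3/5}$. The Sobolev embedding gives $\norm{Y^\sharp}_\tau\lesssim N^{-2/5}\norm Y_{H^{77/80}}$. The geometric mean with weights $\frac25$ and $\frac35$ is free of $N$:
\[
\norm{Y^\sharp}_\tau\le\Xi\big(\cE^{1/2}+\norm Z_2\big)^{3/5}.
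\]
Lemma \ref{lem:coercive} now gives $\norm Z_\tau\le\Xi(\cE^{3/10}+\norm Z_\tau^{3/5})$, and the last term can be absorbed. We conclude that, for each $s<1$ and some $\delta=\delta(s)>0$,
\begin{equation}\label{eq:drift}
\begin{gathered}
\norm Z_\tau+\sup_t\norm{Z_t}_2\le\Xi\cE^{3/10},\qquad y_j\le\Xi M^{-1+\varepsilon}\cE^{1/2},\\
\sup_t\norm{r^{-1/2}Y_t}_{H^s}\le\Xi\cE^{1/2},\qquad\sup_t\norm{Y_t}_{H^s}\le\Xi\cE^{1/2-\delta}.
\end{gathered}
\end{equation}
The last bound follows by interpolation between $L^2$ and $H^{s'}$ with $s<s'<1$. Since $3\tau/10<1$, both $\Xi\norm Z_\tau^\tau$ and $|z|$ are negligible.

\medskip\noindent\emph{Step 4: the term $R$.}
It\^o's formula gives $\E\,T(X,Y,Y,Y)=3\,\E\int T(X_t,Y_t,Y_t,\dot Y_t)\,dt$. Inside the expectation in \eqref{eq:master} we may therefore take $R$ to be
\[
12\int T(X_t,\xi_t,\xi_t+2Y_t,\dot Y_t)\,dt+4\,T(X,Y,Y,Y).
\]
The form $T$ is the average of $(q(f_1,f_2),(r-P_0)q(f_3,f_4))$ over the three pairings of its arguments. As $r$ is bounded on $L^2$ and $L^6$,
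\[
|T(f_1,f_2,f_3,f_4)|\lesssim\norm{f_1}_\infty\norm{f_2}_\infty\norm{f_3}_3\norm{f_4}_2 .
\]
By \eqref{eq:drift} and $H^{1/2}\subset L^3$, the interval $(j-1,j]$ contributes at most $\Xi M^{-1/2+2\varepsilon}\cE^{1-\delta}$ to the integral. This is summable in $j$.

For the other term put $g=(r-P_0)q(Y)$. Then
\[
\norm g_2\le U(Z)^{1/2}+\norm{q(Z)-q(Y)}_2\le\Xi\cE^{1/2}.
\]
Since $P_{>j-2}\,q(P_{\le j-3}Y)=0$ and $r$ is bounded on $L^{16/13}$, we also have
\[
\norm{P_{>j-2}g}_{16/13}\lesssim\norm Y_\tau\norm{P_{>j-3}Y}_2\le\Xi M^{-9/10}\cE^{4/5}.
\]
Interpolation with weights $\frac25$ and $\frac35$ gives $\norm{P_{>j-2}g}_{16/11}\le\Xi M^{-27/50}\cE^{17/25}$, and $16/11$ is the exponent dual to $\tau$. By conservation of momentum,
\[
T(P_jX,Y,Y,Y)=\big(q(P_jX,P_{>j-2}Y),g\big)+\big(q(P_jX,P_{\le j-2}Y),P_{>j-2}g\big).
\]
The two terms are bounded by $\Xi M^{-2/5+\varepsilon}\cE^{1-\delta}$ and $\Xi M^{-1/25+\varepsilon}\cE^{49/50}$ respectively. Their sum over $j$ is negligible.

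\medskip\noindent\emph{Step 5: the term $R'$.}
Apply Lemma \ref{lem:marginal} to $J_t$ and to the marginal pieces of $V_2$ from Lemma \ref{lem:scales}. The resulting bounds are summable over the scales. By \eqref{eq:drift}, $\norm{Y_t}_{H^{3/4}}$ and $\norm{Z_t}_{H^{1/4}}^2$ are negligible uniformly in $t$. So up to a negligible error,
\[
R'=(X,\mu Y)+\tfrac12(Z,\mu Z)-\int\Big((X_t,\mu_tY_t)+\tfrac12(Z_t,\mu_tZ_t)\Big)dt .
\]
Split this expression into shells. In the $i$th shell the processes vanish for $t\le i-1$ and equal their final values for $t\ge i$. By Lemmas \ref{lem:zero} and \ref{lem:marginal}, the multiplier
\[
\mu-\int_i^\infty\mu_t\,dt=\Big(\mu-\int\mu_t\,dt\Big)+\int_0^i\mu_t\,dt
\]
is $O(2^{\varepsilon i})$ on this shell. So is $\mu_t$ for $i-1<t\le i$. The shell therefore contributes at most
\[
C2^{\varepsilon i}\sup_t\big(\norm{P_iX_t}_2\norm{P_iY_t}_2+\norm{P_iZ_t}_2^2\big)\le\Xi\,2^{(2\varepsilon-1/4)i}\cE^{1-\delta}.
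\]
Thus $R'$ is negligible.

\medskip\noindent\emph{Step 6: the terms $U_0$ and $G$.}
We first show that for each $p$, with $\Xi$ having moments bounded uniformly in $p$,
\begin{equation}\label{eq:q}
\big|\widehat{q(X+Z)}(p)-\widehat{q(Z)}(p)\big|\le\jp p\,\Xi\big(1+\norm Y_{H^{3/4}}\big).
\end{equation}
The difference is the Fourier coefficient of $q(X)+2q(X,Y)+2\int q(X,\dot\xi_t)\,dt$. The first term has mean zero and bounded variance. The second is $O(\jp p\norm X_{H^{-3/4}}\norm Y_{H^{3/4}})$. In the third, only momenta of $X$ of size $O(M+\jp p)$ occur. For $M\le\jp p$, the moments of the integrand are $O(\jp p^{1/2}M^{-1/2+\varepsilon})$ by the Cauchy--Schwarz inequality. For $M>\jp p$ its variance is $O(M^{-2})$, by Lemmas \ref{lem:scales} and \ref{lem:chaos}(a). Its mean is zero, because multiplying the process $X_t$ by $e^{i\alpha}$ multiplies it by $e^{2i\alpha}$. This proves \eqref{eq:q}.

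By \eqref{eq:q} and \eqref{eq:drift}, $U_0(X+Z)-U_0(Z)$ is negligible, and so is the second function $G$. The first and the third are at most $\Xi(1+\norm Z_2^2)$, since $\norm X_{H^{-s_0}}\le\Xi$, $\norm{P_jX}_2\le\Xi2^{2j/3}$ and $\Var\norm{P_jX}_2^2\lesssim1$.

For the fourth, expand $\Theta_\zeta(X+\xi+Y)$. Only momenta of order $N$ occur. Directly, $\Var(X,\zeta r^{-1}X)\lesssim N^{-1}$. Lemmas \ref{lem:scales} and \ref{lem:chaos}(a) give $\Var(X,\zeta r^{-1}\xi)\lesssim N^{-2}$ and $(\xi,\zeta r^{-1}\xi)\prec N^{-1}$. The terms containing $Y$ are at most $\Xi N^{1/2-s}(1+\norm{r^{-1/2}Y}_{H^s}^2)$. Taking $s=\frac12+\theta$ gives $N^\theta|\Theta_\zeta(X+Z)|\le\Xi\cE$. The square root of this is negligible, which completes the proof.
\end{proof}

\section{Localization Theorem}\label{sec:loc}

\subsection{Removing the Cutoff}

\begin{prop}\label{prop:cauchy}
Let $\cO$ be a monomial of degree $d$ whose momenta satisfy $\jp{p_i}\le\Lambda$, and let $0<\theta<\frac12$. If $r_0,r_1$ are $(N,A)$-cutoffs and $N\ge N_0$, then
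\[
|I_{r_0}(\cO)|\le C\Lambda^d,\qquad|I_{r_1}(\cO)-I_{r_0}(\cO)|\le C\Lambda^{d+4}N^{-\theta}.
\]
The constants $C$ and $N_0$ depend only on $\T,W,A,d,\theta$.
\end{prop}

\begin{proof}
Let $\chi$ be the odd factor of $\cO$, and let $h$ be a polynomial in $\phi,\bar\phi$. Apply H\"older's inequality to \eqref{eq:reduced} and use Theorem \ref{thm:stability} with its first two functions $G$. For every $(N,A)$-cutoff $r$ this gives
\begin{equation}\label{eq:moment}
|I_r(\cO h)|\le C\Lambda^d\norm h_{L^2(\nu_\chi)} .
\end{equation}
The first claim is the case $h=1$. It implies the second when $\Lambda>N$, so assume $\Lambda\le N$.

Put $r=(1-\lambda)r_0+\lambda r_1$ for $0<\lambda<1$. This is an $(N,A)$-cutoff. On its support the function
\[
\zeta=\lambda(1-\lambda)(r_1-r_0)/r
\]
is even, is bounded by one and vanishes for $|p|_\infty\le N$. Let $\cO'=\bar Q_2\bar Q_1Q_2Q_1\cO$. By \eqref{eq:Dterm} and four integrations by parts,
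\[
\lambda(1-\lambda)\frac d{d\lambda}I_r(\cO)=\sum_p\frac{\zeta(p)}{r(p)}I_r(\cO\cK_p)=\pm I_r\big(\cO'\cdot(\phi,\zeta r^{-1}\phi)\big)=\pm I_r(\cO'\Theta_\zeta).
\]
The last equality holds because $I_r(\cO')=0$, so the divergent constant in $\Theta_\zeta$ does not contribute. The observable $\cO'$ is a sum of boundedly many monomials of degree $d$, with the same momenta as $\cO$ and coefficients $O(\Lambda^4)$. By \eqref{eq:moment} and the fourth case of Theorem \ref{thm:stability},
\begin{equation}\label{eq:derivative}
\Big|\frac d{d\lambda}I_r(\cO)\Big|\le\frac{C\Lambda^{d+4}N^{-\theta}}{\lambda(1-\lambda)} .
\end{equation}

Near the endpoints we use a cruder bound. For $p\ne0$, $e^{-\cK_p/r(p)}$ is a normalized Gaussian whose covariance is $r(p)$ times a matrix with bounded entries. It therefore satisfies a heat equation in $r(p)$, with a second order operator having bounded constant coefficients. Move this operator onto $\cO e^{-\cS_W}$ by integration by parts and sum over $p$. The derivative becomes a sum of $O(N^9)$ integrals of monomials of degree at most $d+4$, with bounded coefficients and momenta $O(N)$. By the first claim it is $O(N^{d+13})$.

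Use this bound within distance $N^{-d-14}$ of the endpoints, and \eqref{eq:derivative} elsewhere. By the continuity statement in Lemma \ref{lem:ibp},
\[
|I_{r_1}(\cO)-I_{r_0}(\cO)|\lesssim\Lambda^{d+4}N^{-\theta}\log N .
\]
The logarithm is removed by starting from a slightly larger $\theta$.
\end{proof}

\subsection{Localization Formula}

\begin{thm}\label{thm:main}
Let $\T$ be a flat three-torus of volume one, and let $W$ be a cubic polynomial on $\C^n$ whose cubic part has no critical point other than the origin. There is a linear functional $I$ on observables such that, for every observable $\cO$, every $A$ and every $\theta<\frac12$,
\[
I_r(\cO)=I(\cO)+O(N^{-\theta})
\]
as $N\to\infty$, uniformly over $(N,A)$-cutoffs $r$. It has the following properties.
\begin{enumerate}[\rm(a)]
\item The correlation functions of $I$ are translation invariant distributions, and $I(Q\cO)=0$ for every supercharge $Q$.
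\item On observables depending only on $\phi,\bar\phi$, the functional $I$ is integration against a finite complex measure $\nu$. This measure is carried by $H^{-s}(\T;\C^n)$ for every $s>\frac12$, and $\int\exp(L\norm\phi_{H^{-s}}^2)\,d|\nu|<\infty$ for all $L$.
\item If $Q\cO=0$ for some supercharge $Q$, then
\[
I(\cO)=I_{\rm const}(\cO).
\]
In particular, if $\cO$ is a holomorphic polynomial in $\phi$, then
\[
I(\cO)=\sum_{W'(z)=0}\mult(z)\,\cO(z),
\]
where $\mult(z)$ is the Milnor number of the critical point and $\cO(z)$ is the value at the constant field $z$. The partition function is $I(1)=2^n$.
\item The theory is not free. There are arbitrarily large momenta $p$ for which the distribution of $\hat\phi(p)$ under $2^{-n}\nu$ is not Gaussian.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\rho_k$ be the indicator function of $|p|_\infty\le2^k$. After enlarging $A$, it is an $(N,A)$-cutoff whenever $N\le2^k\le2N$. Apply Proposition \ref{prop:cauchy} to $\rho_k$ and $\rho_{k+1}$, and sum over the monomials of $\cO$ using the rapid decay of its coefficients. This shows that $I_{\rho_k}(\cO)$ converges at the stated rate. Comparing an arbitrary $(N,A)$-cutoff with such a $\rho_k$ gives the same limit and the same rate.

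Part (a) follows from the first bound in Proposition \ref{prop:cauchy}, the translation invariance of $I_r$, and Lemma \ref{lem:ibp}.

For (b), consider the complex measures $\pi^{-n}\cP_1e^{-U-U_0}dz\,d\gamma$. By Theorem \ref{thm:stability} with $\frac12<s_0<s$, their total variations are bounded and tight on $H^{-s}$. Every weak limit point satisfies the exponential bound, and by uniform integrability its moments are given by $I$. The exponential bound implies that the moments determine the Fourier transform. Hence there is a single limit point $\nu$.

The first formula in (c) is the limit of Proposition \ref{prop:finite}. A holomorphic polynomial in $\phi$ is annihilated by $\bar Q_1$. For such an observable, integrating over the constant modes of $F,\psi,\bar\psi$ and substituting $y=W'(z)$ gives
\[
I_{\rm const}(\cO)=\int_{\C^n}\cO(z)\,|\det W''(z)|^2e^{-|W'(z)|^2}\frac{dz}{\pi^n}
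=\int_{\C^n}\Big(\sum_{W'(z)=y}\cO(z)\Big)e^{-|y|^2}\frac{dy}{\pi^n}.
\]
By \eqref{eq:elliptic} the map $W'$ is proper, and by B\'ezout's theorem it has degree $2^n$. The inner sum, counted with multiplicities, is an entire function of $y$ of polynomial growth. Its Gaussian mean is therefore its value at $y=0$.

For (d), the third case of Theorem \ref{thm:stability} and $I_r(1)=2^n$ give
\[
2^{-n}\int\norm{P_j\phi}_2^2\,d\nu=n\sum_{p\text{ in the $j$th shell}}|p|^{-2}+O(2^{2j/3}).
\]
The sum is of order $2^j$. So every sufficiently high shell contains a $p$ with $\int|\hat\phi(p)|^2d\nu\ne0$, while $\int\hat\phi(p)\,d\nu=0$ by translation invariance. For a Gaussian distribution with these moments, $\exp(L|\hat\phi(p)|^2)$ would fail to be integrable for large $L$. This contradicts (b).
\end{proof}

\begin{thebibliography}{JLW2}

\bibitem[AB]{AB} M. F. Atiyah and R. Bott, \emph{The moment map and equivariant cohomology}, Topology 23 (1984), 1--28.

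\bibitem[AC]{AC} R. Allez and K. Chouk, \emph{The continuous Anderson hamiltonian in dimension two}, arXiv:1511.02718.

\bibitem[ADG]{ADG} S. Albeverio, F. C. De Vecchi and M. Gubinelli, \emph{Elliptic stochastic quantization}, Ann. Probab. 48 (2020).

\bibitem[BB]{BB} J. Bartels and J. B. Bronzan, \emph{Supersymmetry on a lattice}, Phys. Rev. D 28 (1983), 818.

\bibitem[BG]{BG} N. Barashkov and M. Gubinelli, \emph{A variational method for $\Phi^4_3$}, Duke Math. J. 169 (2020); arXiv:1805.10814.

\bibitem[BV]{BV} N. Berline and M. Vergne, \emph{Classes caract\'eristiques \'equivariantes. Formule de localisation en cohomologie \'equivariante}, C. R. Acad. Sci. Paris 295 (1982), 539--541.

\bibitem[DH]{DH} J. J. Duistermaat and G. J. Heckman, \emph{On the variation in the cohomology of the symplectic form of the reduced phase space}, Invent. Math. 69 (1982), 259--268.

\bibitem[GIP]{GIP} M. Gubinelli, P. Imkeller and N. Perkowski, \emph{Paracontrolled distributions and singular PDEs}, Forum Math. Pi 3 (2015), e6.

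\bibitem[GJ]{GJ} J. Glimm and A. Jaffe, \emph{Positivity of the $\phi^4_3$ Hamiltonian}, Fortschr. Phys. 21 (1973), 327--376.

\bibitem[GSR]{GSR} M. T. Grisaru, W. Siegel and M. Ro\v cek, \emph{Improved methods for supergraphs}, Nucl. Phys. B 159 (1979), 429--450.

\bibitem[J]{J} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

\bibitem[JLW1]{JLW1} A. Jaffe, A. Lesniewski and J. Weitsman, \emph{Index of a family of Dirac operators on loop space}, Comm. Math. Phys. 112 (1987), 75--88.

\bibitem[JLW2]{JLW2} A. Jaffe, A. Lesniewski and J. Weitsman, \emph{The two-dimensional, $N=2$ Wess--Zumino model on a cylinder}, Comm. Math. Phys. 114 (1988), 147--165.

\bibitem[KLP]{KLP} A. Klein, L. J. Landau and J. F. Perez, \emph{Supersymmetry and the Parisi--Sourlas dimensional reduction: a rigorous proof}, Comm. Math. Phys. 94 (1984), 459--482.

\bibitem[KS]{KS} D. Kadoh and H. Suzuki, \emph{Supersymmetric nonperturbative formulation of the WZ model in lower dimensions}, Phys. Lett. B 684 (2010); arXiv:0909.3686.

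\bibitem[L]{L} J. Lehec, \emph{Representation formula for the entropy and functional inequalities}, Ann. Inst. H. Poincar\'e Probab. Statist. 49 (2013); arXiv:1006.3028.

\bibitem[MS]{MS} J. Magnen and R. S\'en\'eor, \emph{Yukawa quantum field theory in three dimensions $(Y_3)$}, Ann. New York Acad. Sci. 337 (1980).

\bibitem[P]{P} V. Pestun, \emph{Localization of gauge theory on a four-sphere and supersymmetric Wilson loops}, Comm. Math. Phys. 313 (2012), 71--129.

\bibitem[Se]{Se} E. Seiler, \emph{Schwinger functions for the Yukawa model in two dimensions with space-time cutoff}, Comm. Math. Phys. 42 (1975), 163--182.

\bibitem[Si]{Si} B. Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., Amer. Math. Soc., 2005.

\bibitem[SV]{SV} V. Serganova and D. Vaintrob, \emph{Localization for CS manifolds and volume of homogeneous superspaces}, arXiv preprint, 2022.

\bibitem[SZ]{SZ} A. Schwarz and O. Zaboronsky, \emph{Supersymmetry and localization}, Comm. Math. Phys. 183 (1997), 463--476.

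\bibitem[W]{W} E. Witten, \emph{Supersymmetry and Morse theory}, J. Differential Geom. 17 (1982), 661--692.

\bibitem[Z]{Z} V. Zakharevich, \emph{Localization and stationary phase approximation on supermanifolds}, arXiv preprint, 2017.

\end{thebibliography}

\end{document}
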